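\documentclass[11pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{definition}{Definition}[section]
\def\R{{\bf R}}
\def\M{{\bf M}}
\def\S{{\bf S}}
\def\be{\begin{equation}}
\def\ee{\end{equation}}

\begin{document}

\title[Backward limits and universal noncollapsing]{\bf Backward limits of ancient $\kappa$ solutions and universal noncollapsing in all dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that an $n$ dimensional ancient $\kappa$ solution of the Ricci flow contains a diffeomorphic copy of its backward limit as an open subset, whose complement has Hausdorff dimension at most $n-3$. The bound is sharp. In particular the solution and its backward limit have the same fundamental group.

As an application, Perelman's universal noncollapsing theorem is extended to every dimension, with no pinching assumption. The best noncollapsing constant of a $\kappa$ solution is comparable to $1/|\pi_1|$, with constants depending only on $n$.
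\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

This paper determines how an ancient $\kappa$ solution of the Ricci flow, of any dimension, is related to its backward limit. By construction, the backward limit sees only a region of size $\sqrt{|t|}$ at time $t$. That region is usually a negligible part of the time slice, and it misses the points of largest curvature. We show that it nevertheless sweeps out the whole manifold as $t\to-\infty$, except for a closed set of codimension at least three.

Our motivation is universal noncollapsing. Perelman's study of three dimensional singularities \cite{P:1}, \cite{P:2} rests on three properties of $\kappa$ solutions. Their backward limits are shrinking solitons. For fixed $\kappa$ they form a compact family, up to scaling. Finally, except for quotients of the round sphere, they are all $\kappa_0$ noncollapsed for one absolute constant $\kappa_0$. The last property makes the estimates on singularity models independent of the flow which produced them. Q.~S. Zhang \cite{Z:1} revisited this part of the theory, deriving the first property from Gaussian bounds for the conjugate heat kernel and describing how the third one follows from the neck and cap structure of the solutions.

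In higher dimensions the backward limits still exist and, by Munteanu and Wang \cite{MW:1}, have the form $(N\times\R^m)/\Gamma$, where $N$ is a compact symmetric space. Perelman's proof of precompactness also carries over. Universal noncollapsing, on the other hand, was available only in special situations. Chen and Zhu \cite{ChZ:1} proved it in dimension four under restricted isotropic pinching, and Brendle \cite{Br:1}, \cite{Br:2} proved it in higher dimensions under pinching conditions such as uniformly positive isotropic curvature. See also \cite{LZ:1} and \cite{He:1} for solutions with backward limit $\S^{n-1}\times\R$. In all these cases the solution is built from necks and caps. A general $\kappa$ solution is not, as the examples of Lai \cite{La:1} show.

The difficulty is the group $\Gamma$. There are finitely many $N$ in each dimension, but one must exclude a simply connected solution whose backward limit is a quotient by a very large group. Bamler \cite{Ba:1} proved, for general noncollapsed ancient flows, that $\Gamma$ maps onto the fundamental group of the solution. He also pointed out that this map can have a kernel: Appleton's steady solitons \cite{Ap:1} are simply connected, and their backward limits are $(\S^3/{\bf Z}_p)\times\R$ with $p$ arbitrarily large. For $\kappa$ solutions of Type I there is no kernel, by Y. Li \cite{Li:1} and by Lynch and Royo Abrego \cite{LR:1}. We prove that there is none for any $\kappa$ solution. The consequence, Theorem \ref{thuniv} below, is that every $n$ dimensional $\kappa$ solution $\M$ is noncollapsed with the constant
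\[
\frac{c_n}{|\pi_1(\M)|},
\]
and that this is optimal up to the value of $c_n$. To our knowledge, neither statement was known in this generality for any $n\ge4$.

The proof does not describe the regions of high curvature. Instead we fix a point of the manifold and follow it backward in time. The sublevel sets of the potential of the conjugate heat kernel are eventually nested, and their union is a copy of the backward limit. At a point outside this union the volume element grows faster than any power of $|t|$. We show that this growth has to be shared by at least three directions. Indeed, if it were confined to two, a limit flow would split off a surface, and a noncollapsed ancient surface is a round sphere, whose area grows only linearly. Since the diameter of a compact set grows at most linearly, the exceptional points must then form a set of codimension three. This last step adapts the covering argument by which Douady and Oesterl\'e \cite{DO:1} bounded the dimension of attractors. These arguments occupy Section 2. The applications are in Section 3, and a general position lemma is proved in the appendix.

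We now fix notation and state the result. Throughout, $\M$ is a connected manifold of dimension $n\ge3$, and $R$, $Ric$, $Rm$ are the curvatures of $g(t)$. We write $d(x,y,t)$ for the distance, $B(x,r;t)$ for the open geodesic ball, and $|\cdot|_t$ for the volume with respect to $g(t)$. Backward time is $\tau=-t$. The constants $c_n$, $C_n$ depend only on $n$, while $c$, $C$ may also depend on $\kappa$. All of them may change from line to line.

\begin{definition}
A nonflat solution $(\M,g(t))$, $t\in(-\infty,0]$, of $\partial_tg=-2Ric$ is an ancient $\kappa$ solution if the following hold.

1. Each $g(t)$ is complete and has nonnegative curvature operator.

2. The curvature is bounded on compact time intervals.

3. It is $\kappa$ noncollapsed on all scales: $|B(x,r;t)|_t\ge\kappa r^n$ whenever $|Rm|\le r^{-2}$ on $B(x,r;t)\times[t-r^2,t]$.
\end{definition}

Fix $x_0\in\M$ and let
\[
\ell(x,\tau)=\frac1{2\sqrt\tau}\inf_\gamma\int_0^\tau\sqrt s\,\big(R(\gamma(s),-s)+|\gamma'(s)|^2_{g(-s)}\big)\,ds
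\]
be the reduced distance, where $\gamma(0)=x_0$ and $\gamma(\tau)=x$. For each $\tau$ there is a point $z_\tau$ with $\ell(z_\tau,\tau)\le n/2$. Given $\tau_i\to\infty$, a subsequence of the flows
\be\label{rescale}
\big(\M,\ \tau_i^{-1}g(-\tau_i\tau),\ z_{\tau_i}\big),\qquad \tau\in(0,\infty),
\ee
converges smoothly to a nonflat gradient shrinking soliton $\M_\infty$, and $\ell(\cdot,\tau_i\tau)$ converges locally uniformly to its normalized potential $\ell_\infty$ (\cite{P:1}, 11.2; \cite{MT:1}, Chapter 9). We call $\M_\infty$ a {\it backward limit}. By Corollary 4 in \cite{MW:1},
\be\label{limit}
\M_\infty=(N\times\R^m)/\Gamma,\qquad g_\infty=\tau g_N+dy^2,\qquad \ell_\infty=\frac{|y|^2}{4\tau}+\frac k2 .
\ee
Here $N$ is a simply connected compact symmetric space of dimension $k=n-m\ge2$ with $Ric(g_N)=g_N/2$, and $\Gamma\subset{\rm Isom}(N)\times O(m)$ is a finite group acting freely.

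Finally, define
\[
I(x,\tau)=\int_0^\tau R(x,-s)\,ds,\qquad
Z=\Big\{x\in\M\ \Big|\ \lim_{\tau\to\infty}\frac{I(x,\tau)}{\ln\tau}=\infty\Big\}.
\]
Thus $Z$ is the set of points at which the volume element grows faster than every power of $\tau$.

\begin{theorem}\label{th1.1}
Let $(\M,g(t))$ be an $n$ dimensional ancient $\kappa$ solution, and let $\M_\infty=(N\times\R^m)/\Gamma$ be any of its backward limits.

(i) The set $Z$ is closed and $\M\setminus Z$ is diffeomorphic to $\M_\infty$. For every $x\in\M\setminus Z$,
\[
\lim_{t\to-\infty}|t|\,R(x,t)=\tfrac12\dim N .
\]

(ii) The Hausdorff dimension of $Z$ is at most $n-3$.

(iii) The inclusion $\M\setminus Z\to\M$ induces an isomorphism on $\pi_1$ and a surjection on $\pi_2$. In particular $\Gamma\cong\pi_1(\M)$.
\end{theorem}

{\it Remark.} Let $\M$ be the product of the three dimensional Bryant soliton with $\R^{n-3}$. The scalar curvature at the tip $o$ is constant in time, so $Z$ contains $\{o\}\times\R^{n-3}$. Hence (ii) is sharp. The backward limit is $\S^2\times\R^{n-2}$, so the map on $\pi_2$ need not be injective. Appleton's solitons show that (iii) fails if the sign condition on the curvature is dropped.

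By (iii), the backward limits of simply connected $\kappa$ solutions of dimension $n$ are exactly the finitely many products $N\times\R^m$. Each of them occurs, as its own backward limit.

\section{Proof of Theorem \ref{th1.1}: the backward limit inside the solution}

The proof has five steps. The first three give part (i), and the last two give part (ii). We begin by listing the known results which will be used. Let
\[
G(x,\tau)=(4\pi\tau)^{-n/2}e^{-f(x,\tau)}
\]
be the fundamental solution of the conjugate heat equation $\Delta u-Ru-\partial_\tau u=0$ with pole at $(x_0,0)$. It has total mass one at each time.

\medskip
(F1) By Hamilton's Harnack inequality \cite{H:3}, $\partial_tR\ge0$. We may therefore rescale so that $0<R\le1$ on $\M\times(-\infty,0]$. Then $|Rm|\le C_n$, and noncollapsing gives a positive lower bound for the injectivity radius which is independent of $t$ \cite{CGT:1}. The metrics $g(-\tau)$ are nondecreasing in $\tau$, and by Lemma 8.3(b) in \cite{P:1},
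\be\label{dist}
d(x,y,-\tau)\le d(x,y,0)+C\tau .
\ee

(F2) For fixed $n$ and $\kappa$, any sequence of pointed $\kappa$ solutions with $R(x_i,0)=1$ has a subsequence converging smoothly to a complete, $\kappa$ noncollapsed ancient flow with nonnegative curvature operator. Consequently
\be\label{deriv}
|\nabla Rm|\le CR^{3/2},\qquad |\partial_tR|\le CR^2 .
\ee
See \cite{P:1}, 11.7, and, for general $n$, Chapter 20 of \cite{Cetc:1}. No global curvature bound for the limit is asserted or needed.

(F3) For all $x,y\in\M$ and $\tau>0$ (\cite{Ye:1}, Lemma 3.2; \cite{MT:1}, Lemma 9.25),
\be\label{lquad}
c_n\frac{d^2(x,y,-\tau)}\tau-2\ell(x,\tau)-C_n\le\ell(y,\tau)\le2\ell(x,\tau)+C_n\frac{d^2(x,y,-\tau)}\tau .
\ee

(F4) One has $f\le\ell$ (\cite{P:1}, Corollary 9.5). Y. Zhang (\cite{Zy:1}, Corollary 1.4) proved the Gaussian bounds
\be\label{gauss}
c\,\frac{d^2(x,z_\tau,-\tau)}\tau-C\le f(x,\tau)\le C\,\frac{d^2(x,z_\tau,-\tau)}\tau+C .
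\ee
Together with (\ref{lquad}), these give
\be\label{fl}
c\,\ell-C\le f\le\ell .
\ee

\medskip
{\bf Step 1.} The limit of the heat kernel.

We show that, along a subsequence of any convergent sequence (\ref{rescale}), the functions $f(\cdot,\tau_i\tau)$ converge in $C^\infty_{loc}$ to
\be\label{finfty}
f_\infty=\frac{|y|^2}{4\tau}+a,\qquad\text{where}\quad e^a=\frac{{\rm Vol}(N)}{(4\pi)^{k/2}|\Gamma|},\quad a\le\frac k2 .
\ee
This is essentially contained in Section 4 of \cite{Zy:1}. We include a direct argument.

By (\ref{fl}), the rescaled kernels are locally bounded above and away from zero. Interior parabolic estimates give a subsequence converging smoothly to a positive solution $u$ of the conjugate heat equation on $\M_\infty\times(0,\infty)$. By (\ref{gauss}) and volume comparison, $u$ has mass one. Lift $u$ to $N\times\R^m$ and put $w=\tau^{k/2}u$. By (\ref{limit}) and (\ref{fl}),
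\[
\partial_\tau w=\Delta_yw+\tau^{-1}\Delta_Nw,\qquad 0<w\le C\tau^{-m/2}e^{-c|y|^2/\tau}.
\]
If $\Delta_N\phi=-\lambda\phi$, then $v=\tau^\lambda\int_Nw\phi$ solves the heat equation on $\R^m$, and $v(\tau)=e^{(\tau-s)\Delta}v(s)$ for $0<s<\tau$. Let $s\to0$. When $\lambda>0$, we have $\|v(s)\|_{L^1}=O(s^\lambda)$, so $v=0$. When $\lambda=0$, the mass of $v(s)$ is constant and concentrates at the origin, so $v$ is a multiple of the Euclidean heat kernel. Thus $f_\infty=|y|^2/(4\tau)+a$. The value of $a$ follows from the mass, and $a\le k/2$ follows from $f\le\ell$.

For later use, note that on $\M_\infty$
\be\label{ident}
-\tau\,\partial_\tau f_\infty=\tau|\nabla f_\infty|^2=f_\infty-a,\qquad \tau R=\frac k2 .
\ee

\medskip
{\bf Step 2.} The sublevel sets of $f$ are nested.

For each $A\ge n$ there is $\bar\tau(A)$ such that
\be\label{inward}
\tau\,\partial_\tau f(x,\tau)\le-1\ \text{ and }\ \nabla f(x,\tau)\ne0,\qquad\text{if }\ \tau\ge\bar\tau(A),\ \ n\le f(x,\tau)\le A .
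\ee
Otherwise there are counterexamples $(x_i,\tau_i)$ with $\tau_i\to\infty$. By (\ref{gauss}), the points $x_i$ stay at bounded distance from the base points in (\ref{rescale}). So a subsequence converges to a point of a backward limit at which $f_\infty-a\ge n/2>1$. This contradicts Step 1 and (\ref{ident}).

For $\tau\ge\bar\tau(n)$ put
\[
D_\tau=\{x\in\M\ |\ f(x,\tau)\le n\},\qquad \Omega=\bigcup_{\tau\ge\bar\tau(n)}D_\tau .
\]
Each $D_\tau$ contains $z_\tau$ and is compact, by (\ref{gauss}). By (\ref{inward}), its boundary is smooth (possibly empty), and $D_\tau\subset{\rm int}\,D_{\tau'}$ for $\tau<\tau'$. Hence $\Omega$ is open.

Fix $\tau_*\ge\bar\tau(n)$. For each $x\in\Omega\setminus{\rm int}\,D_{\tau_*}$ there is exactly one $\rho(x)\ge\tau_*$ with $f(x,\rho(x))=n$. By (\ref{inward}) and the implicit function theorem, $\rho$ is smooth and has no critical points. It is proper, since $\{\rho\le\tau\}=D_\tau\setminus{\rm int}\,D_{\tau_*}$, and $\{\rho=\tau_*\}=\partial D_{\tau_*}$. Its gradient flow therefore identifies $\Omega\setminus{\rm int}\,D_{\tau_*}$ with $\partial D_{\tau_*}\times[\tau_*,\infty)$. It follows that $\Omega$ is diffeomorphic to ${\rm int}\,D_{\tau_*}$.

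Now let $\M_\infty$ be any backward limit, arising from a sequence $\tau_i$. The function $f_\infty(\cdot,1)$ is proper and has $n$ as a regular value. By (\ref{gauss}), the sets $D_{\tau_i}$ stay at bounded distance from the base points in (\ref{rescale}). So Step 1 shows that, for large $i$ along a subsequence, $D_{\tau_i}$ is diffeomorphic to
\[
\{f_\infty(\cdot,1)\le n\}=\big(N\times\{|y|^2\le4(n-a)\}\big)/\Gamma .
\]
A radial stretching of $\R^m$ commutes with $\Gamma$, and identifies the interior of this set with $\M_\infty$. We conclude that
\be\label{diffeo}
\Omega\ \text{ is diffeomorphic to }\ \M_\infty .
\ee
Since $\M_\infty$ deformation retracts onto the closed $k$ manifold $(N\times\{0\})/\Gamma$, the number $k$ is the top degree in which $H_*(\Omega;{\bf Z}_2)$ is nonzero. In particular it is the same for all backward limits.

\medskip
{\bf Step 3.} $\Omega=\M\setminus Z$.

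Let $x\in\Omega$. Then $f(x,\tau)\le n$ for all large $\tau$, so by (\ref{gauss}) the point $x$ stays at bounded distance from the base points in every sequence (\ref{rescale}). By (\ref{ident}), $\tau R(x,-\tau)\to k/2$. In particular $x\notin Z$.

Let $x\notin\Omega$, so that $f(x,\tau)>n$ for all $\tau\ge\bar\tau(n)$. Suppose that $f(x,\tau)\le A$ at some time $\tau\ge\bar\tau(A)$. From then on, (\ref{inward}) forces $f(x,\cdot)$ to decrease at a rate of at least $1/\tau$ until it reaches $n$. This is impossible. Therefore $f(x,\tau)\to\infty$, and by (\ref{fl}) also $\ell(x,\tau)\to\infty$. Put
\[
J(\tau)=\frac1{\sqrt\tau}\int_0^\tau\sqrt s\,R(x,-s)\,ds .
\]
Test the definition of $\ell$ with a curve which goes from $x_0$ to $x$ during $[0,1]$ and then stays at $x$. This gives $\ell(x,\tau)\le C(x)+J(\tau)/2$ for $\tau\ge1$, so $J(\tau)\to\infty$. Since $J'+J/(2\tau)=R(x,-\tau)$, we have
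\[
I(x,\tau)=J(\tau)+\int_0^\tau\frac{J(s)}{2s}\,ds .
\]
Hence $I(x,\tau)/\ln\tau\to\infty$, that is, $x\in Z$. Together with (\ref{diffeo}), this proves part (i).

\medskip
{\bf Step 4.} An inequality for the Ricci eigenvalues.

Let $0\le\lambda_1\le\dots\le\lambda_n$ be the eigenvalues of $Ric$. We claim that there is $c_0=c_0(n,\kappa)>0$ such that
\be\label{key}
\lambda_1+\dots+\lambda_{n-2}+\frac{\partial_tR}R\ \ge\ c_0R\qquad\text{on }\M\times(-\infty,0].
\ee
All terms on the left are nonnegative. So if the claim is false, (F2) produces a complete noncollapsed ancient flow with nonnegative curvature operator, and a point $(p,0)$ in it, such that
\be\label{badpoint}
R(p,0)=1,\qquad \partial_tR(p,0)=0,\qquad {\rm rank}\,Ric(p,0)\le2 .
\ee
The limit inherits (\ref{deriv}) and $\partial_tR\ge0$. By (\ref{deriv}), its scalar curvature is positive everywhere. Nonnegative sectional curvature gives $\lambda_n\le R/2$, so $Ric$ has rank at least two everywhere. We apply Hamilton's strong maximum principle (\cite{H:2}, Lemma 8.2), whose proof is local, to the Ricci tensor. It shows that the rank is exactly two for all $t\le0$, and that the kernel is parallel and independent of $t$. Hence the universal cover of the limit is $\Sigma\times\R^{n-2}$, where $\Sigma$ is a complete, noncollapsed ancient flow on a surface, with $R>0$.

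Next we check that $\Sigma$ has bounded curvature. For $q\in\Sigma$, let $r=cR(q,0)^{-1/2}$ with $c$ small. By (\ref{deriv}), $R(\cdot,0)$ is comparable to $R(q,0)$ on $B(q,r;0)$. Since $\partial_tR\ge0$, noncollapsing applies to this ball, and so
\[
\int_{B(q,r;0)}R\,dg(0)\ge c'>0
\]
with $c'$ independent of $q$. If $R(\cdot,0)$ were unbounded, there would be infinitely many disjoint balls of this kind. But the total curvature of $\Sigma$ is finite by the Cohn-Vossen inequality. So $R$ is bounded at time $0$, and hence at all earlier times.

Thus $\Sigma$ is a two dimensional $\kappa$ solution, possibly with another $\kappa$. It is therefore a shrinking round sphere (\cite{P:1}, Corollary 11.3). On a shrinking round sphere $\partial_tR=R^2$, which contradicts (\ref{badpoint}). This proves (\ref{key}).

\medskip
{\bf Step 5.} The dimension of $Z$.

Suppose that $Z$ has Hausdorff dimension larger than $n-3$. By Frostman's lemma (\cite{Ma:1}, Theorem 8.8), applied in a coordinate chart, there are $\epsilon\in(0,1)$, a compact set $K\subset Z$, and a nonzero finite Borel measure $\mu$ supported in $K$, such that
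\be\label{frostman}
\mu\big(B(y,r;0)\big)\le r^{\,n-3+\epsilon}\qquad\text{for all }y\in\M,\ r>0 .
\ee
We keep $\mu$ fixed and estimate its mass on balls of earlier metrics. The argument uses a large constant $T$, to be chosen depending only on $n$, $c_0$ and $\epsilon$, and a small constant $\delta\in(0,1)$ depending on $T$.

Fix $x\in K$. Since $I(x,\tau)\to\infty$, we can define $0=s_0<s_1<\cdots$ by
\[
I(x,s_j)=jT ,
\]
and $s_j\to\infty$ because $R\le1$. Write $g_j=g(-s_j)$, and let $d_j$ and $B_j$ be the distance and the balls of $g_j$.

\smallskip
{\it (a) Comparison with constant metrics.} If $\delta$ is small, independently of $x$ and $j$, then in $g_{j+1}$ normal coordinates centered at $x$,
\be\label{const}
\tfrac12\,g_l(x)\le g_l(y)\le2\,g_l(x)\qquad\text{for }y\in B_{j+1}(x,\delta),\quad l=j,\ j+1 .
\ee
Here $g_l(x)$ is regarded as a quadratic form with constant coefficients.

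To see this, let $y\in B_{j+1}(x,\delta)$ and $\tau\in[s_j,s_{j+1}]$. Then $d(x,y,-\tau)<\delta$. By (\ref{deriv}) the function $R^{-1/2}\ge1$ is uniformly Lipschitz, so $R(y,-\tau)\le2R(x,-\tau)$ when $\delta$ is small. Using (\ref{deriv}) and $R\le1$ again,
\[
\int_{s_j}^{s_{j+1}}R(y,-\tau)\,d\tau\le2T,\qquad \int_{s_j}^{s_{j+1}}|\nabla Ric|(y,-\tau)\,d\tau\le CT .
\]
The first bound gives $e^{-4T}g_{j+1}\le g(-\tau)\le g_{j+1}$ at $y$. The time derivative of the Christoffel symbols is bounded by $C_n|\nabla Ric|$, so the second bound gives $|\nabla^{g_{j+1}}g_j|_{g_{j+1}}\le C(T)$ on $B_{j+1}(x,\delta)$. By (F1), the normal coordinates exist on a ball of fixed radius, and along radial geodesics the coordinate vector fields differ from parallel ones by $O(\delta^2)$. So the coefficients of $g_j$ and $g_{j+1}$ vary by at most $C(T)\delta$ on $B_{j+1}(x,\delta)$. Both $g_j(x)$ and $g_{j+1}(x)$ are at least $e^{-4T}$ times the Euclidean metric, and (\ref{const}) follows.

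\smallskip
{\it (b) Three directions expand.} Rotate the coordinates so that
\[
g_j(x)={\rm diag}(\sigma_1^{-2},\dots,\sigma_n^{-2}),\qquad 1\le\sigma_1\le\dots\le\sigma_n ,
\]
and put $\sigma=\sigma_{n-2}$. With respect to $\tau$, the logarithmic derivative of the volume element at $x$ is $R$. That of the area element of a fixed plane in $T_x\M$ is at most $\lambda_{n-1}+\lambda_n$. Hence
\[
\sigma_1\cdots\sigma_n=\exp\int_{s_j}^{s_{j+1}}R\,d\tau,\qquad
\sigma_{n-1}\sigma_n\le\exp\int_{s_j}^{s_{j+1}}(\lambda_{n-1}+\lambda_n)\,d\tau .
\]
Divide the first relation by the second and use (\ref{key}). The result is
\be\label{sigma}
\sigma^{n-2}\ge\sigma_1\cdots\sigma_{n-2}\ge\exp\int_{s_j}^{s_{j+1}}\big(c_0R+\partial_\tau\ln R\big)\,d\tau
=e^{c_0T}\,\frac{R(x,-s_{j+1})}{R(x,-s_j)} .
\ee

\smallskip
{\it (c) A recursion.} Define
\[
Q_j=\sup\Big\{\frac{\mu(B_j(y,r))}{r^{\,n-3+\epsilon}}\ \Big|\ y\in\M,\ r>0,\ d_j(x,y)+2r\le\delta\Big\}.
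\]
By (\ref{frostman}), $Q_0\le1$. We claim that
\be\label{rec}
Q_{j+1}\le C_n\,\sigma^{-\epsilon}\,Q_j .
\ee

Take $y$ and $r$ with $d_{j+1}(x,y)+2r\le\delta$. Then $B_{j+1}(y,r)\subset B_{j+1}(x,\delta-r)$. By (\ref{const}), $B_{j+1}(y,r)$ lies in the Euclidean ball of radius $2r$ around $y$. Tile the coordinate space by boxes whose sides have length $r/(4n\sigma)$ in the first $n-3$ directions, and $r/(4n)$ in the last three. At most $C_n\sigma^{n-3}$ of them meet $B_{j+1}(y,r)$.

Consider such a box, and pick a point $y'$ in its intersection with $B_{j+1}(y,r)$. The box has Euclidean diameter less than $r$, so it lies in the region where (\ref{const}) holds. Each of its sides has length at most $r/(4n\sigma)$ with respect to $g_j(x)$, because $\sigma_l\ge1$ for all $l$ and $\sigma_l\ge\sigma$ for $l\ge n-2$. So the box is contained in $B_j(y',r')$, where $r'=r/(2\sigma)$. This ball is admissible in the definition of $Q_j$, since $d_j\le d_{j+1}$ gives
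\[
d_j(x,y')+2r'\le d_{j+1}(x,y)+r+r\le\delta .
\]
Summing over the boxes, we obtain
\[
\mu\big(B_{j+1}(y,r)\big)\le C_n\,\sigma^{n-3}\,Q_j\Big(\frac r{2\sigma}\Big)^{n-3+\epsilon},
\]
which proves (\ref{rec}).

Let $\theta=\epsilon/(n-2)\in(0,1)$. We now choose $T$ so large that $C_ne^{-\theta c_0T}\le e^{-1}$, where $C_n$ is the constant in (\ref{rec}). Then we fix $\delta$ as in (a). Insert (\ref{sigma}) into (\ref{rec}) and iterate. The curvature ratios telescope, and
\[
Q_j\le e^{-j}\Big(\frac{R(x,0)}{R(x,-s_j)}\Big)^\theta\le e^{-j}(1+Cs_j).
\]
In the last step we used $|\partial_t(R^{-1})|\le C$ and $R(x,0)\le1$. If $s_j\le\tau<s_{j+1}$, then $B(x,\delta/2;-\tau)\subset B_j(x,\delta/2)$ and $j\ge I(x,\tau)/T-1$. Therefore
\be\label{decay}
\mu\big(B(x,\delta/2;-\tau)\big)\le C(1+\tau)\,e^{-I(x,\tau)/T}\qquad\text{for all }x\in K,\ \tau\ge0 .
\ee

\smallskip
{\it (d) The contradiction.} For integers $p\ge2$ let
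\[
K_p=\{x\in K\ |\ I(x,\tau)\ge(n+2)T\ln\tau\ \text{ for all }\tau\ge p\}.
\]
These sets are closed, and their union is $K$ because $K\subset Z$. Fix $p$ and let $\tau\ge p$. By (\ref{dist}), the diameter of $K$ in $g(-\tau)$ is at most $C'\tau$, where $C'$ denotes constants independent of $\tau$. By the Bishop--Gromov comparison, a maximal $\delta/2$ separated subset of $K_p$ in this metric has at most $C'\tau^n$ points. The balls of radius $\delta/2$ around them cover $K_p$, so (\ref{decay}) gives
\[
\mu(K_p)\le C'\,\tau^n\cdot\tau\cdot\tau^{-(n+2)} .
\]
Letting $\tau\to\infty$, we find $\mu(K_p)=0$ for every $p$. Hence $\mu=0$, a contradiction. Part (ii) is proven.

\medskip
By (ii) and Lemma \ref{genpos} in the appendix, the inclusion $\M\setminus Z\to\M$ induces an isomorphism on $\pi_1$ and a surjection on $\pi_2$. By (i), $\pi_1(\M\setminus Z)\cong\pi_1(\M_\infty)\cong\Gamma$. This gives (iii) and completes the proof of Theorem \ref{th1.1}. \qed

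\section{Applications to universal noncollapsing}

For a space $N$ as in (\ref{limit}), put
\[
\Theta(N)=\frac{{\rm Vol}(N,g_N)}{(4\pi e)^{k/2}} .
\]
By Cartan's classification, only finitely many $N$ have dimension at most $n$. So $\Theta(N)\ge c_n$, and the volume and curvature of $N$ are at most $C_n$.

\begin{theorem}\label{thuniv}
For each $n\ge3$ there are constants $c_n,C_n>0$ with the following property. Let $(\M,g(t))$ be an $n$ dimensional ancient $\kappa$ solution for some $\kappa>0$. Let $\kappa(\M)$ be the largest constant with which it is noncollapsed on all scales. Then
\[
\frac{c_n}{|\pi_1(\M)|}\ \le\ \kappa(\M)\ \le\ \frac{C_n}{|\pi_1(\M)|}.
\]
In particular, every simply connected $n$ dimensional $\kappa$ solution is $c_n$ noncollapsed.
\end{theorem}

{\bf Proof.} Suppose that $|Rm|\le r^{-2}$ on $B(x_0,r;t_0)\times[t_0-r^2,t_0]$. After discarding later times and translating, we may assume $t_0=0$. We use $x_0$ as the base point of $\ell$. Perelman's reduced volume
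\[
V(\tau)=\int_\M(4\pi\tau)^{-n/2}e^{-\ell(x,\tau)}\,dg(x,-\tau)
\]
is nonincreasing (\cite{P:1}, 7.1). By Fatou's lemma, (\ref{limit}) and Theorem \ref{th1.1} (iii),
\be\label{Vlower}
V(r^2)\ge\int_{\M_\infty}(4\pi)^{-n/2}e^{-\ell_\infty(\cdot,1)}\,dg_\infty(1)=\frac{\Theta(N)}{|\Gamma|}\ge\frac{c_n}{|\pi_1(\M)|}.
\ee
On the other hand, the constant curve shows that $\ell(x_0,r^2)\le C_n$. So (\ref{lquad}) gives $\ell(y,r^2)\ge c_nd^2(x_0,y,-r^2)/r^2-C_n$. Summing over annuli and using the Bishop--Gromov comparison, we get
\[
V(r^2)\le C_nr^{-n}|B(x_0,r;-r^2)|_{-r^2}\le C_nr^{-n}|B(x_0,r;0)|_0 .
\]
The last inequality holds because $B(x_0,r;-r^2)\subset B(x_0,r;0)$, and because the curvature hypothesis bounds the change of the volume element on this ball. Comparing with (\ref{Vlower}), we obtain the lower bound for $\kappa(\M)$.

For the upper bound, choose $r_n>0$ such that $|Rm|\le r_n^{-2}/2$ for $\tau\ge1$ on all the flows (\ref{limit}) of dimension $n$. At $\tau=1$, a ball of radius $r_n$ centered on $(N\times\{0\})/\Gamma$ lies in $(N\times\{|y|<r_n\})/\Gamma$. Its volume is thus at most $C_n/|\Gamma|$. For large $i$, the corresponding balls in the flows (\ref{rescale}) satisfy the curvature hypothesis in the definition of noncollapsing. Passing to the limit gives $\kappa(\M)\,r_n^n\le C_n/|\Gamma|$, and $|\Gamma|=|\pi_1(\M)|$. \qed

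\medskip
The theorem applies, for instance, to every noncompact $\kappa$ solution with positive sectional curvature, since such a manifold is diffeomorphic to $\R^n$. This includes all noncollapsed steady gradient solitons with positive curvature operator. It also removes $\kappa$ from the basic estimates of the theory.

\begin{proposition}\label{pruniv}
Let $(\M,g(t))$ be an $n$ dimensional ancient $\kappa$ solution for some $\kappa>0$, with backward limit $(N\times\R^m)/\Gamma$.

(i) The limit of the Nash entropy is
\[
\mu_\infty=\lim_{\tau\to\infty}\Big(\int_\M f\,G\,dg(-\tau)-\frac n2\Big)=\ln\frac{\Theta(N)}{|\pi_1(\M)|}.
\]
In particular it takes only finitely many values on simply connected solutions of dimension $n$.

(ii) For all $t\le0$ and $v\in C_0^\infty(\M)$,
\[
\Big(\int|v|^{2n/(n-2)}dg(t)\Big)^{(n-2)/n}\le C_n\,|\pi_1(\M)|^{2/n}\int\big(4|\nabla v|^2+Rv^2\big)\,dg(t).
\]

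(iii) If $\M$ is simply connected, then the Gaussian bounds (\ref{gauss}) hold with constants depending only on $n$, and the injectivity radius at $(x,t)$ is at least $c_nR(x,t)^{-1/2}$.

(iv) The family of all simply connected, pointed $\kappa$ solutions of dimension $n$ with $R(x,0)=1$, where $\kappa$ ranges over $(0,\infty)$, is precompact in the smooth pointed topology.
\end{proposition}

{\bf Proof.} By Step 1, (\ref{gauss}) and volume comparison, the integral in (i) converges to $m/2+a$. So $\mu_\infty=a-k/2$, and (i) follows from (\ref{finfty}) and Theorem \ref{th1.1} (iii). Chan, Ma and Zhang \cite{CMZ:1}, \cite{CMZ:2} proved the Sobolev inequality in (ii) with the constant $C_ne^{-2\mu_\infty/n}$, so (ii) follows from (i).

When $\M$ is simply connected, Theorem \ref{thuniv} lets us take $\kappa=c_n$ in (F2) and (F4). This gives (iv) and the first assertion of (iii). By (\ref{deriv}) and (F1), the ball of radius $c_nR(x,t)^{-1/2}$ around $x$ then satisfies the curvature hypothesis in the definition of noncollapsing. The injectivity radius bound follows from \cite{CGT:1}. \qed

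\medskip
In low dimensions the dependence on $\pi_1(\M)$ can be traded for a short list of exceptions. The case $n=3$ below is Perelman's theorem (\cite{P:2}, 1.5), here obtained without necks and caps. The case $n=4$ is Theorem 3.5 of \cite{ChZ:1} with the pinching hypothesis removed.

\begin{proposition}
There is $\kappa_0>0$ such that every ancient $\kappa$ solution of dimension $3$ or $4$ is $\kappa_0$ noncollapsed, unless it is a metric quotient of the round $\S^3$ or of the round $\S^3\times\R$.
\end{proposition}

{\bf Proof.} By Theorem \ref{thuniv}, we may assume $|\pi_1(\M)|>4$. The group $\Gamma\cong\pi_1(\M)$ acts freely on $N\times\{0\}$, so its order divides the Euler characteristic of $N$. The possible $N$ are $\S^2$, $\S^3$, $\S^4$, ${\bf CP}^2$ and $\S^2\times\S^2$, with Euler characteristics $2,0,2,3,4$. Hence $N=\S^3$.

If $n=3$, the backward limit is compact and round. So $\M$ is compact, and for every $\eta<1/3$ the pinching $Ric\ge\eta Rg$ holds at arbitrarily early times. This pinching is preserved \cite{H:1}, and therefore $\M$ is round.

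If $n=4$, apply Theorem \ref{th1.1} to the universal cover of $\M$. The limit of $|t|R$ in part (i) is unchanged, so the backward limit of the cover is $\S^3\times\R$. By Hebbar \cite{He:1}, the cover is then the round cylinder, the Bryant soliton on $\R^4$, or Perelman's solution on $\S^4$. No finite group of order larger than two acts freely on $\R^4$ or $\S^4$. So $\M$ is a quotient of the cylinder. \qed

\medskip
{\it Remark.} For $n\ge5$ the exceptions are more numerous. The product of a lens space $\S^3/{\bf Z}_p$ with any simply connected $\kappa$ solution is a $\kappa$ solution with fundamental group ${\bf Z}_p$. By Theorem \ref{thuniv}, its best noncollapsing constant is comparable to $1/p$. This is why the general statement is phrased in terms of $\pi_1(\M)$.

\section{Appendix}

We record the standard general position argument used at the end of Section 2.

\begin{lemma}\label{genpos}
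Let $\M$ be a connected smooth manifold of dimension $n\ge3$, and let $Z\subset\M$ be a closed set of Hausdorff dimension less than $n-2$. Then the inclusion $\M\setminus Z\to\M$ induces an isomorphism on $\pi_1$ and a surjection on $\pi_2$.
\end{lemma}

{\bf Proof.} Embed $\M$ in some $\R^q$, and let $\Pi$ be the retraction of a tubular neighborhood onto $\M$. Let $P$ be a compact manifold of dimension $p\le2$, possibly with boundary, and let $\phi:P\to\M$ be smooth. For $v$ in a small ball $U\subset\R^q$ centered at the origin, put
\[
\Phi(\xi,v)=\Pi(\phi(\xi)+v).
\]
The map $\Phi:P\times U\to\M$ is a submersion, already in the variable $v$. So $\Phi^{-1}(Z)$ is locally diffeomorphic to a subset of $Z\times\R^{p+q-n}$, and its Hausdorff dimension is less than $(n-2)+(p+q-n)\le q$. Its projection to $U$ thus has measure zero. Hence there are arbitrarily small $v$ for which $\Phi(\cdot,v)$ misses $Z$.

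Since $Z$ is closed, for small $v$ the homotopy $\Phi(\cdot,sv)$, $0\le s\le1$, avoids $Z$ on any given compact subset of $\phi^{-1}(\M\setminus Z)$. Taking $P$ to be an interval, with its endpoints as the compact subset, we see that $\M\setminus Z$ is connected. Taking $P=\S^1$ or $\S^2$, with the base point as the compact subset, gives surjectivity on $\pi_1$ and $\pi_2$. Finally, let $P$ be a disc whose boundary is mapped into $\M\setminus Z$. The boundary loop is homotopic in $\M\setminus Z$ to the boundary of $\Phi(\cdot,v)$, which is contractible in $\M\setminus Z$. This gives injectivity on $\pi_1$. \qed

\end{document}
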